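\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\kk}{\Bbbk}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\qb}[2]{\binom{#1}{#2}_{\!q}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Hilbert schemes of points do not have polynomial point counts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the class of the Hilbert scheme of points of affine space in the Grothendieck ring of complex varieties is in general not a polynomial in the class of the affine line. More precisely, its Hodge--Deligne polynomial has off-diagonal terms. Its number of points over $\F_q$ is therefore neither a polynomial nor a quasi-polynomial in $q$.
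\end{abstract}

\maketitle

\section{Introduction}

The Hilbert scheme $\Hilb_d(\A^n)$, introduced by Grothendieck, parametrizes the subschemes of length $d$ of affine $n$-space. For $n\leq 2$ it is paved by affine spaces~\cite{ES}, so that its class in the Grothendieck ring $K_0(\mathrm{Var}_\C)$ is a polynomial in $\mathbb{L}=[\A^1]$. Graffeo, Monavari, Moschetti and Ricolfi~\cite{GMMR} computed this class for $d\leq 8$ and all $n$, and again found polynomials in $\mathbb{L}$. The virtual motive of $\Hilb_d(\A^3)$ is a Laurent polynomial in $\mathbb{L}^{1/2}$~\cite{BBS}, and $\Hilb_d(\A^\infty)$ has the motive of a Grassmannian~\cite{HJNTY}. It has remained open whether $[\Hilb_d(\A^n)]$ is always a polynomial in $\mathbb{L}$.

We answer this question in the negative. Deligne's mixed Hodge theory attaches to a variety $X$ its \textit{Hodge--Deligne polynomial} $E(X)\in\Z[u,v]$. It depends only on the class of $X$, and $E(\A^1)=uv$.

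\begin{thm}[see Theorem~\ref{thmmain}]\label{thmmainintro}
There is an integer $d$ such that, for all but finitely many $n$, the following holds:
\begin{enumerate}
\item $E(\Hilb_d(\A^n))$ is not a polynomial in $uv$;
\item the class of $\Hilb_d(\A^n)$ in $K_0(\mathrm{Var}_\C)$ does not lie in $\Z[\mathbb{L}]$;
\item $\#\Hilb_d(\A^n)(\F_q)$ is not a quasi-polynomial in $q$, even after discarding finitely many characteristics.
\end{enumerate}
The same is true for $\Hilb_d(\mathbb{P}^n)$ and for the punctual Hilbert scheme $\Hilb_d(\A^n,0)$.
\end{thm}

Hilbert schemes of points are known to have complicated pieces. Jelisiejew~\cite{Jel} proved that they satisfy Murphy's law up to retraction, and Farkas, Pandharipande and Sammartano~\cite{FPS} constructed irrational components. Results of this kind do not decide the question, because the contribution of one piece to $E$ may be cancelled by those of the other pieces, most of which are unknown. For the same reason, it would not be enough to find a class of non-Tate type in cohomology. Our task is to rule out cancellation, and we do so in two steps.

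One step isolates a single stratum. By letting $n$ and $d$ vary, we show that the Hodge--Deligne polynomials of the punctual Hilbert schemes determine, linearly over $\Q(uv)$, those of the loci of algebras with given numbers of generators and relations. The algebras with the fewest relations are defined by quadrics. The other step deals with these.

\begin{thm}[see Theorem~\ref{thmquadrics}]\label{thmquadricsintro}
Let $Q$ be the variety of subspaces of codimension $127$ of the space of quadrics in $40$ variables which generate all cubics. Then $E(Q)$ is not a polynomial in $uv$.
\end{thm}

We do not compute $E(Q)$. We count the points of $Q$ modulo the cyclotomic polynomial $\Phi_{20}(q)$, by localizing with respect to a Sylow $\Phi_{20}$-torus of $\GL_{40}$ in the sense of Brou\'e and Malle~\cite{BM}. The rational fixed points have a cyclic symmetry of order $20$, which leaves few enough cases to treat by hand. All of them give polynomials, except for one family that gives a K3 surface.

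Extracting a stratum from linear combinations of point counts is in the spirit of the work of Belkale and Brosnan~\cite{BB} on graph hypersurfaces. The K3 surface parametrizes a configuration of ten points and ten lines in the plane; such surfaces were studied by Sink~\cite{Sink}. We meet it through linearized trinomials, whose behaviour over $\F_{q^7}$ and $\F_{q^8}$ was determined by Csajb\'ok, Marino, Polverino and Zhou~\cite{CMPZ}. We prove directly what we need about these objects. Our method requires many variables, and does not decide the case $n=3$.

Throughout, schemes are separated and of finite type over $\Z$, and $E(X)$ means $E(X_\C)$. We write $\kk$ for an algebraic closure of $\F_q$, $F$ for the $q$-th power Frobenius, and $\qb{a}{b}$ for the Gaussian binomial coefficient. A function of $q$ is \textit{polynomial} if it is given by an element of $\Q[q]$.

\section{Hodge numbers and point counts}

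\subsection{Counting functions}

By definition,
$$E(X)=\sum_{i,a,b}(-1)^i\,h^{a,b}\big(H^i_c(X(\C))\big)\,u^av^b.$$
We use the following theorem of Katz~\cite[Theorem 6.1.2]{Katz}.

\begin{thm}\label{thmkatz}
Let $R\subset\C$ be a finitely generated ring. If two separated $R$-schemes of finite type have the same number of points over every finite field over $R$, then their complex fibers have the same Hodge--Deligne polynomial.
\end{thm}

A \textit{counting function} is a function of $q$ which, outside finitely many characteristics, is a finite sum $f(q)=\sum_i r_i(q)\,\#X_i(\F_q)$, where the $X_i$ are schemes and $r_i\in\Q(q)$. We call it \textit{integral} if one can take $r_i\in\Z[q]$. Put $L=uv$. After clearing denominators, Theorem~\ref{thmkatz} shows that
$$E(f)=\sum_i r_i(L)E(X_i)\ \in\ \Q(L)[u,v]=\bigoplus_{j\in\Z}\Q(L)\,u^j$$
depends only on $f$. We say that $f$ is \textit{Tate} if $E(f)\in\Q(L)$, and we write $\varepsilon(f)\in\Q(L)$ for the coefficient of $u^2$ in this decomposition. The same terms apply to schemes.

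The Tate functions form a vector space over $\Q(q)$ on which $\varepsilon$ vanishes. If $f$ is integral then $\varepsilon(f)\in\Z[L]$. If $X_\C$ is an irreducible surface then $\varepsilon(X)$ is the geometric genus of a smooth projective model, since curves and points do not contribute to $\varepsilon$.

\subsection{Twisted point counts}

Let $X$ be a quasi-projective scheme with an action of a cyclic group $\langle\sigma\rangle$ of order $r$. We write $X^{\sigma F}$ for the set of fixed points of $\sigma F$ on $X(\kk)$, and put
$$[X,\sigma](q)=\sum_{j\in(\Z/r)^\times}\#X^{\sigma^jF}.$$
Let $C_t$ be the subgroup of order $t$. Counting the $C_t$-orbits that are stable under $F$ gives $\sum_{g\in C_t}\#X^{gF}=t\cdot\#(X/C_t)(\F_q)$ for $q$ prime to $r$. By M\"obius inversion,
\begin{equation}\label{eqmobius}
[X,\sigma](q)=\sum_{t\mid r}\mu(r/t)\,t\cdot\#(X/C_t)(\F_q).
\end{equation}
In particular $[X,\sigma]$ is an integral counting function.

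\subsection{A K3 surface}

Let $Y\subset\Gm^{10}$, with coordinates $(b_i)_{i\in\Z/10}$, be defined by
$$M(b_9)\cdots M(b_1)M(b_0)=1,\qquad\text{where}\quad M(b)=\begin{pmatrix}0&1&0\\0&0&1\\1&b&0\end{pmatrix}\in\mathrm{SL}_3.$$
This equation says that all solutions of the recurrence $f_{i+3}=b_if_{i+1}+f_i$ have period $10$. The shift $\sigma:(b_i)\mapsto(b_{i+1})$ acts on $Y$.

\begin{prop}\label{propk3}
The variety $Y_\C$ is irreducible and birational to a K3 surface. Moreover $\varepsilon([Y,\sigma])\in\{\pm1,\pm4\}$.
\end{prop}

\begin{proof}
We work over $\C$. The characteristic polynomial of $M(b')M(b)$ is $t(t-b)(t-b')-1$. If $b+b'=bb'=1+2\cos(2\pi/5)$, its roots are three distinct fifth roots of unity, and so $(b,b',\ldots,b,b')\in Y$. Thus $Y$ is not empty. All its components have dimension at least $10-\dim\mathrm{SL}_3=2$.

The solution of the recurrence with $(f_0,f_1,f_2)=(0,0,1)$ satisfies
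$$f_6=b_1b_3,\qquad f_7=b_1+b_4,\qquad f_{-4}=1-b_6b_7b_8,\qquad f_{-3}=b_7b_8.$$
On $Y$ we therefore have $b_1+b_4=b_7b_8$ and $b_1b_3+b_6b_7b_8=1$, together with the shifts of these equations. In terms of $c_j=b_{3j}$ they read
$$c_{j-1}c_{j+2}=c_j+c_{j+1},\qquad c_{j-2}c_{j+2}+c_{j-3}c_jc_{j+3}=1.$$
By the first equation, the map $Y\to\Gm^3$ given by $(x,y,z)=(c_{-1},c_0,c_1)$ is injective. By the second, with $j=0$, its image lies in the surface
$$Z:\quad y(x+y)(y+z)+(xz+x+y)(xz+y+z)=xyz.$$

Put $p=xz$ and $h=y^2(y+1)$. The equation of $Z$ is $P_0+(x+z)P_1=0$, where
$$P_0=p^2+(2y+1)p+h,\qquad P_1=p+y^2+y.$$
These polynomials are coprime, so the locus $P_1\neq0$ is dense in $Z$. On this locus we can use the coordinates $p$, $y$ and $\eta=(x-z)P_1$, subject to
$$\eta^2=P_0^2-4pP_1^2=(p^2-p+h)^2+4yp^2(p-y-1).$$
The substitution $\eta=p^2-p+h+2p^2X$ turns this into
$$X(X+1)\,p^2-(X+y)\,p+y(y+1)(yX+1)=0.$$
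This quadratic equation in $p$ has coprime coefficients, and its discriminant
$$\Delta=(X+y)^2-4y(y+1)X(X+1)(yX+1)$$
is not a square. Hence $Z$ is irreducible, and so is $Y$, and both are birational to the double plane defined by $\Delta$. With $\xi=-4hX$ we have $16h^2\Delta=\xi^3+a_2\xi^2+a_4\xi+a_6$, where
$$a_2=1-4y(y+1)^2,\qquad a_4=8y^3(y+1)(2y+1),\qquad a_6=16y^6(y+1)^2.$$
For $y=-\frac12$ this cubic is $\xi^3+\frac32\xi^2+\frac1{16}$, which is separable. We have thus found a Weierstrass equation of an elliptic surface over the $y$-line, with $\deg a_i\leq 2i$.

Such a surface is K3 if the equation is minimal at all points of $\mathbb{P}^1$~\cite{SS}. For this it suffices that $a_2^2-3a_4$, viewed as a binary form of degree $8$, has no zero of order $\geq4$. As a polynomial it has degree $6$ and leading coefficient $16$, so it vanishes to order $2$ at infinity. Modulo $3$ it equals $a_2^2$, and $a_2$ is separable modulo $3$ because $a_2'\equiv-(y+1)$ and $a_2(-1)=1$. So its finite zeros also have order at most $2$. This proves the first claim.

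The shift acts on the line of holomorphic $2$-forms by a root of unity of order $1$, $2$, $5$ or $10$. The number $\varepsilon(Y/C_t)$ is $1$ if $C_t$ acts trivially on this line, and $0$ otherwise. In the four cases, (\ref{eqmobius}) gives $\varepsilon([Y,\sigma])=4$, $-4$, $-1$ and $1$ respectively.
\end{proof}

\subsection{Sparse vectors}\label{parsparse}

Let $(e_i)_{i\in\Z/10}$ be the basis of $\kk^{10}$. The semilinear map $\sum c_ie_i\mapsto\sum c_i^qe_{i+1}$ defines an $\F_q$-structure on $\kk^{10}$, and we call a subspace \textit{stable} if it is preserved by this map. A subspace \textit{meets} a set $D\subset\Z/10$ if it contains a non-zero vector supported on $D$, and \textit{avoids} $D$ otherwise. Let $N_D(\rho)$ be the number of stable subspaces of dimension $\rho$ that meet $D$. It does not change when $D$ is translated.

Put $K=\F_{q^{10}}$. An $\F_q$-rational linear map from $\kk^{10}$ to the standard space $\kk^\kappa$ has the form $e_i\mapsto F^ip$, for a unique $p\in K^\kappa$. Its kernel is stable, and meets $D$ exactly when the vectors $(F^ip)_{i\in D}$ are linearly dependent. Sorting the maps by their kernel, we get
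\begin{equation}\label{eqkernel}
\#\{p\in K^\kappa : (F^ip)_{i\in D}\text{ dependent}\}=\sum_{r\leq\kappa}N_D(10-r)\prod_{i=0}^{r-1}(q^\kappa-q^i).
\end{equation}
We call $D$ \textit{elementary} if it is empty, or an arithmetic progression, or a translate of $\{0,5,j\}$ or of $\{0,5,j,j+5\}$ with $j\neq0,5$. We call $D$ \textit{exceptional} if it is a translate of $\{0,j,3j\}$ with $j\in(\Z/10)^\times$. Both classes are preserved by the affine group of $\Z/10$.

\begin{lem}\label{lemsets}
\begin{enumerate}
\item A set with at most three elements is elementary or exceptional. The $40$ translates of the sets $\{0,j,3j\}$, $j\in(\Z/10)^\times$, are distinct.
\item If $D=-D$ and $D\cap(D+D)=\varnothing$, then $D$ is elementary.
\end{enumerate}
\end{lem}

\begin{proof}
Every non-empty subset of $\Z/5$ is an arithmetic progression. So a subset of $\Z/10$ whose elements all have the same parity is elementary.

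(1) We may assume that $D$ has three elements, of mixed parity, no two of which differ by $5$. Up to an affine map $D=\{0,1,i\}$ with $i\neq5,6$. For $i=2,9$ this is a progression. For $i=3,4,7,8$ it is a translate of $\{0,j,3j\}$ with $j=1,3,7,9$. The gaps of these four sets are $(1,2,7)$, $(1,3,6)$, $(1,6,3)$, $(1,7,2)$, and no two of these sequences, or of their rotations, agree.

(2) We have $0\notin D$. We may assume that $D$ has an even element and, after multiplying by a unit, that $2\in D$. Then $1,4\notin D$, and $D$ does not contain both $3$ and $5$. So $D$ is $\{2,8\}$, $\{2,5,8\}$ or $\{2,7,3,8\}$.
\end{proof}

\begin{lem}\label{lemelementary}
If $D$ is elementary, then $N_D(\rho)$ is polynomial for every $\rho$. If $|D|\leq1$, or if $D$ consists of two elements of the same parity, then $N_D(\rho)=0$ for $\rho\leq7$.
\end{lem}

\begin{proof}
The system (\ref{eqkernel}) is triangular, and a rational function with integer values at all prime powers is polynomial. So for the first claim it suffices to show that the left-hand side of (\ref{eqkernel}) is polynomial. In each case below we put $\tau=F^j$.

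Let $D=\{0,j,\ldots,(t-1)j\}$ have $t$ elements. The vectors $p,\tau p,\ldots,\tau^{t-1}p$ are dependent if and only if all the $\tau^ip$ span a space of dimension $<t$. By Galois descent, this means that the coordinates of $p$ span a space of dimension $<t$ over $K^\tau=\F_{q^g}$, where $g=\gcd(j,10)$. We are thus counting the matrices over $\F_{q^g}$ of size $(10/g)\times\kappa$ and rank $<t$, whose number is polynomial. We also see that a stable subspace meeting $D$ has codimension at most $g(t-1)$, which gives the second claim.

In the two remaining cases, $p$ and $F^5p$ span $\Pi\otimes K$ for a subspace $\Pi\subset\F_{q^5}^\kappa$. The number of $p$ with $\dim\Pi\leq1$ is polynomial, and every plane $\Pi$ comes from $|\GL_2(\F_{q^5})|$ vectors $p$. So it suffices to count planes. Note that $\tau$ generates the Galois group of $\F_{q^5}/\F_q$.

For $D=\{0,5,j\}$ the condition is $\tau p\in\Pi\otimes K$. Applying $F^5$, we see that this means $\tau\Pi=\Pi$, that is, $\Pi$ is defined over $\F_q$.

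For $D=\{0,5,j,j+5\}$ the condition is $\Pi\cap\tau\Pi\neq0$. Consider the pairs $(\ell,\Pi)$ where $\ell$ is a line with $\ell+\tau^{-1}\ell\subset\Pi$. If $\ell$ is defined over $\F_q$ then $\Pi$ is any plane containing it; otherwise $\Pi$ is determined by $\ell$. So the number of pairs is polynomial. The planes defined over $\F_q$ occur in $q^5+1$ pairs, and the other planes with $\Pi\cap\tau\Pi\neq0$ occur in exactly one.
\end{proof}

\begin{lem}\label{lemexceptional}
If $D$ is exceptional, then $N_D(\rho)=0$ for $\rho<7$. Moreover
$$\sum_{D\text{ exceptional}}N_D(7)=10\,\frac{q^{10}-1}{q-1}\,[Y,\sigma](q).$$
\end{lem}

\begin{proof}
Let $D=\{0,j,3j\}$ and $\tau=F^j$, a generator of the Galois group of $K/\F_q$. The map attached to $p\in K^\kappa$ is surjective if and only if $p,\tau p,\ldots,\tau^{\kappa-1}p$ is a basis. For $\kappa\geq4$ the vectors $p,\tau p,\tau^3p$ are then independent, which proves the first claim.

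For $\kappa=3$, let $P$ be the matrix with rows $p,\tau p,\tau^2p$. Then $N_D(7)\,|\GL_3(\F_q)|$ is the number of $p$ such that $P$ is invertible and $\tau^3p=ap+b\,\tau p$ for some $a,b\in K$. Here $a=\tau(\det P)/\det P$ has norm $1$, and replacing $p$ by $\lambda p$ multiplies $a$ by $\tau^3(\lambda)/\lambda$. Since $\tau^3$ also generates the Galois group, Hilbert's Theorem 90 shows that every $K^\times$-orbit of such vectors has exactly $q-1$ elements with $a=1$.

The vectors with $a=1$ correspond to the pairs $(b,P)\in K\times\GL_3(K)$ with $\tau P=M(b)P$. By Theorem 90 for $\GL_3$, this equation has $|\GL_3(\F_q)|$ solutions $P$ if $M(\tau^9b)\cdots M(\tau b)M(b)=1$, and none otherwise. The condition fails for $b=0$, as $M(0)$ has order $3$. It therefore says that $(\tau^ib)_i\in Y$. The points of $Y$ of this form are the fixed points of $\sigma^{-j'}F$, where $jj'=1$ in $\Z/10$. Hence
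$$N_D(7)=\frac{q^{10}-1}{q-1}\,\#Y^{\sigma^{-j'}F},$$
and we sum over the $40$ sets of Lemma~\ref{lemsets} (1).
\end{proof}

\section{Algebras defined by quadrics}

\subsection{Localization}

Let $S_k$ be the space of forms of degree $k$ in $40$ variables $x_i,y_i$, indexed by $i\in\Z/20$. Let $Q$ be the open subscheme of the Grassmannian that consists of the $127$-dimensional subspaces $\Omega\subset S_2^*$ with $S_1\cdot\Omega^\perp=S_3$. Equivalently, $\Omega\in Q$ if the only $\theta\in S_3^*$ such that
\begin{equation}\label{eqtheta}
\theta(z\,\cdot\,)\in\Omega\quad\text{for every variable }z
\end{equation}
is $\theta=0$. The group $\GL_{40}$ acts on $Q$. Let $w\in\GL_{40}$ be the shift $x_i\mapsto x_{i+1}$, $y_i\mapsto y_{i+1}$.

Let $\zeta\in\C$ be a primitive $20$-th root of unity. We give $x_i$ the weight $(\zeta^i,0)$ and $y_i$ the weight $(0,\zeta^i)$ in the lattice $\Z[\zeta]^2$. A non-zero complex number is a sum of two numbers of modulus one in at most one way, up to order. Hence the weight spaces of $S_2$ are lines, except for that of weight zero, which has the basis
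$$\alpha_i=x_ix_{i+10},\qquad\beta_i=y_iy_{i+10}\qquad(i\in\Z/10).$$
Let $Q_0\subset Q$ be the locus of subspaces that are homogeneous for this grading.

\begin{prop}\label{proploc}
There is an integral counting function $g$ such that
$$8\,\#Q(\F_q)=8\,\#Q_0^{wF}+\Phi_{20}(q)\,g(q).$$
\end{prop}

\begin{proof}
By Lang's theorem for $\GL_{40}$, we have $\#Q^{w^jF}=\#Q(\F_q)$ for all $j$, so that $[Q,w]=8\,\#Q(\F_q)$. Multiplying all indices by $j\in(\Z/20)^\times$ preserves $Q_0$ and conjugates $w$ to $w^j$, so that $[Q_0,w]=8\,\#Q_0^{wF}$.

Let $Q_\Sigma\subset Q$ be the locus where the set of non-zero Pl\"ucker coordinates, for the monomial basis, is $\Sigma$. Let $\Lambda_\Sigma\subset\Z[\zeta]^2$ be the subgroup generated by the differences of the weights of these coordinates. Then $Q_0$ is the union of the $Q_\Sigma$ with $\Lambda_\Sigma=0$. A stratum contributes to $[Q,w]$ only if $w\Sigma=\Sigma$. In that case $\Lambda_\Sigma$ is a $\Z[\zeta]$-module, say of rank $r$.

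The torus $T_\Sigma$ with character group $\Lambda_\Sigma$ is a subtorus of $\Gm^\Sigma/\Gm$, hence a direct factor. It preserves $Q_\Sigma\subset\Gm^\Sigma/\Gm$. So $Q_\Sigma$ is a trivial $T_\Sigma$-torsor over a quasi-affine scheme $Q'_\Sigma$, on which $w$ acts. For $j\in(\Z/20)^\times$ the characteristic polynomial of $w^j$ on $\Lambda_\Sigma$ is $\Phi_{20}^r$, so $w^jF$ has $\Phi_{20}(q)^r$ fixed points on $T_\Sigma$. Lang's theorem for $T_\Sigma$ now gives
$$[Q_\Sigma,w]=\Phi_{20}(q)^r\,[Q'_\Sigma,w].$$
We sum over the $w$-stable sets $\Sigma$ with $r\geq1$ and use (\ref{eqmobius}).
\end{proof}

\subsection{The homogeneous points}

\begin{prop}\label{propfixed}
The function
$$\#Q_0^{wF}+20\,\frac{q^{10}-1}{q-1}\,[Y,\sigma](q)$$
is polynomial.
\end{prop}

\begin{proof}
A homogeneous subspace $\Omega\subset S_2^*$ is given by a set $\Gamma$ of quadratic monomials of non-zero weight, whose dual vectors belong to $\Omega$, and by a subspace
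$$W\subset\langle\alpha_i\rangle^*\oplus\langle\beta_i\rangle^*=\kk^{10}\oplus\kk^{10}.$$
It is fixed by $wF$ when $w\Gamma=\Gamma$ and $W$ is stable, for the $\F_q$-structure of \S\ref{parsparse} on each summand. The shift acts freely on the monomials of non-zero weight. Since $127=|\Gamma|+\dim W$ and $\dim W\leq20$, the set $\Gamma$ consists of six orbits and $\dim W=7$. We fix $\Gamma$ and count the $W$ for which $\Omega\in Q$.

View $\theta\in S_3^*$ as a function on cubic monomials. Condition (\ref{eqtheta}) has two parts: $\theta$ vanishes on every monomial that has a quadratic divisor of non-zero weight outside $\Gamma$; and for each variable $z$, the vector $(\theta(z\alpha_i),\theta(z\beta_i))_i$ lies in $W$. The monomials $z\alpha_i$, $z\beta_i$ are pairwise distinct, so the latter conditions involve disjoint sets of values of $\theta$. Hence $\Omega\in Q$ if and only if:
\begin{itemize}
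\item[(a)] no cubic monomial has all its quadratic divisors in $\Gamma$ (in particular, $\Gamma$ contains no square);
\item[(b)] for each variable $z$, no non-zero vector of $W$ is supported on
$$\{\alpha_i : zx_i,\,zx_{i+10}\in\Gamma\}\cup\{\beta_i : zy_i,\,zy_{i+10}\in\Gamma\}.$$
\end{itemize}
Condition (a) involves neither $W$ nor $q$, and we assume it from now on. By stability, it suffices to test (b) for $z=x_0$ and $z=y_0$. Define three subsets of $\Z/10$ by
\begin{gather*}
A=\{i : x_0x_i,\,x_0x_{i+10}\in\Gamma\},\qquad B=\{i : y_0y_i,\,y_0y_{i+10}\in\Gamma\},\\
C=\{i : x_0y_i,\,x_0y_{i+10}\in\Gamma\}.
\end{gather*}
The supports to be tested are $(A,C)$ and $(-C,B)$. An orbit in $\Gamma$ of monomials in the $x_i$ has two elements divisible by $x_0$, while an orbit of mixed monomials has one. Therefore
\begin{equation}\label{eqbudget}
|A|+|B|+2|C|\leq6.
\end{equation}
We have $A=-A$. If $i,j,i+j\in A$, then $x_0x_ix_{i+j}$ violates (a). So $A$ is elementary by Lemma~\ref{lemsets} (2), and so is $B$.

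Let $W_1$ and $W_2$ be the intersections of $W$ with the two summands $\kk^{10}$. The projections of $W$ to these summands are stable of dimension at most $7$, so the second claim of Lemma~\ref{lemelementary} applies to them. If $|C|\leq1$, they avoid $\pm C$. If $|C|\geq2$, then by (\ref{eqbudget}) each of $A$ and $B$ is empty or of the form $\{i,-i\}$, and the projections avoid $A$ and $B$. In both cases, (b) says that $W_1$ avoids $D_1$ and $W_2$ avoids $D_2$, where
$$(D_1,D_2)=(A,B)\ \text{ if }|C|\leq1,\qquad(D_1,D_2)=(-C,C)\ \text{ if }|C|\geq2.$$

Given $W_1$ and $W_2$ of dimensions $\rho_1$ and $\rho_2$, the quotient $W/(W_1\oplus W_2)$ is the graph of an arbitrary rational isomorphism between subspaces of $\kk^{10}/W_1$ and $\kk^{10}/W_2$ of dimension $t=7-\rho_1-\rho_2$. So the number of $W$ satisfying (b) is
$$\sum_{\rho_1+\rho_2+t=7}|\GL_t(\F_q)|\prod_{i=1}^2\qb{10-\rho_i}{t}\left(\qb{10}{\rho_i}-N_{D_i}(\rho_i)\right).$$
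By Lemmas~\ref{lemsets} and~\ref{lemelementary}, this is polynomial unless $C$ is exceptional.

If $C$ is exceptional, it accounts for all six orbits and thus determines $\Gamma$. This $\Gamma$ consists of mixed monomials, so it does satisfy (a). By the first claim of Lemma~\ref{lemexceptional}, the sum above equals $\qb{20}{7}-N_{-C}(7)-N_C(7)$. We conclude by the second claim of that lemma.
\end{proof}

\begin{thm}\label{thmquadrics}
We have $\varepsilon(Q)\neq0$. In particular $Q$ is not Tate.
\end{thm}

\begin{proof}
Propositions~\ref{proploc} and~\ref{propfixed} give, in $\Q[L]$,
$$\varepsilon(Q)\equiv-20\,\frac{L^{10}-1}{L-1}\,\varepsilon([Y,\sigma])\pmod{\Phi_{20}(L)}.$$
By Proposition~\ref{propk3}, $\varepsilon([Y,\sigma])$ is a non-zero integer. Since $\zeta^{10}=-1$, the right-hand side does not vanish at $L=\zeta$.
\end{proof}

\section{Hilbert schemes of points}

\subsection{Multiplication tables}

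In this section an \textit{algebra} is a finite-dimensional commutative, associative and nilpotent $\F_q$-algebra $\n$, without unit. We count algebra structures on a fixed vector space, as in~\cite{Poo}. Put $e(\n)=\dim\n/\n^2$. Let $z(\n)$ be the dimension of the space of \textit{cocycles}, that is, of symmetric bilinear forms $\phi$ on $\n$ with $\phi(ab,c)=\phi(a,bc)$. Let $T(m,e,z)$ be the number of algebra structures on $\F_q^m$ with $e(\n)=e$ and $z(\n)=z$, and put $T(m,e)=\sum_zT(m,e,z)$. These are counting functions.

Let $\m$ be the ideal of the origin in the polynomial ring in $n$ variables. A point $J$ of $\Hilb_{m+1}(\A^n,0)$ with a basis of $\m/J$ is the same as an algebra structure on $\F_q^m$ with an $n$-tuple of generators. By Nakayama's lemma the number of such tuples is $\pi_{m,e}(q^n)$, where
$$\pi_{m,e}(X)=X^{m-e}\prod_{i=0}^{e-1}(X-q^i).$$
We obtain the following form of the stratification by embedding dimension (compare~\cite{GMMR}):
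\begin{equation}\label{eqpunctual}
|\GL_m(\F_q)|\cdot\#\Hilb_{m+1}(\A^n,0)(\F_q)=\sum_{e=0}^m\pi_{m,e}(q^n)\,T(m,e).
\end{equation}

\begin{lem}\label{lemstratum}
The function $T(167,40,820)$ is the product of $\#Q(\F_q)$ and a non-zero element of $\Q(q)$.
\end{lem}

\begin{proof}
Take $n=40$. The algebras with $e(\n)=40$ are the quotients $\m/J$ with $J\subset\m^2$. The value of a cocycle of $\m$ on two monomials depends only on their product, so the cocycles of $\m/J$ are the forms $\lambda(ab)$ with $\lambda\in(\m^2/\m J)^*$. Since $\dim\m^2/\m^3=820$, we have $z(\m/J)=820$ if and only if $\m J=\m^3$. This means that $J=I+\m^3$ for a subspace $I\subset S_2$ with $S_1I=S_3$. Finally $\dim\m/J=167$ if and only if $I$ has codimension $127$. Counting as above, we get
$$|\GL_{167}(\F_q)|\cdot\#Q(\F_q)=\pi_{167,40}(q^{40})\,T(167,40,820).\qedhere$$
\end{proof}

\subsection{Separating the strata}

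Let $\mathcal{V}$ be the $\Q(q)$-vector space spanned by all the functions $T(m,e)$.

\begin{prop}\label{propsep}
For all $m,e,z$, we have $T(m,e,z)\in\mathcal{V}$.
\end{prop}

Let $V=\F_q^e$ and $U=\F_q^k$, and let $R(e,k)$ be the number of algebra structures $\n$ on $V\oplus U$ with $\n^2\subset U$. We refine this number in two ways. We write $R^z(e,k)$ for the number of such structures with $z(\n)=z$, and $R_s(e,k)$ for the number of those for which the subspace
$$U_0=\{a\in U : a\n=0\}$$
has dimension $s$. Counting in two ways the algebra structures on $\F_q^{e+k}$ together with a $k$-dimensional subspace containing $\n^2$, we find
\begin{equation}\label{eqdouble}
\qb{e+k}{e}R^z(e,k)=\sum_{e'\geq e}\qb{e'}{e}T(e+k,e',z).
\end{equation}
In particular $R(e,k)\in\mathcal{V}$.

\begin{lem}\label{lemsocle}
For all $e,k,s$, we have $R_s(e,k)\in\mathcal{V}$.
\end{lem}

\begin{proof}
Fix $k$. A structure counted by $R(e,k)$ consists of an algebra structure on $U$, a linear map $\rho:V\to\mathrm{End}(U)$ and a symmetric bilinear map $\gamma:V\times V\to U$. Nilpotency follows from that of $U$. Associativity amounts to
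$$\rho(x)(ab)=(\rho(x)a)b,\qquad\gamma(x,x')a=\rho(x)\rho(x')a,\qquad\rho(x)\gamma(x',x'')=\rho(x')\gamma(x,x'')$$
for $a,b\in U$ and $x,x',x''\in V$.

Fix the algebra $U$ and the image $I$ of $\rho$, of dimension $t\leq k^2$. These data determine $U_0$; let $s$ be its dimension. There are $\prod_{i=0}^{t-1}(q^e-q^i)$ choices for $\rho$, a number that vanishes for $e<t$. Given $\rho$, write $V=\ker\rho\oplus V'$ with $V'\cong I$.

The last two equations force $\gamma(\ker\rho,V)\subset U_0$. Conversely, a solution $\gamma$ on $V'$ extends by zero to a solution on $V$, and adding to a solution any symmetric map with values in $U_0$ gives a solution. So the number of choices for $\gamma$ is
$$\nu\cdot q^{s\binom{e+1}{2}-s\binom{t+1}{2}},$$
where $\nu$, the number of solutions on $V'$, depends only on $U$ and $I$. It follows that
$$R_s(e,k)=\sum_{t=0}^{k^2}c_{s,t}(q)\,q^{s\binom{e+1}{2}+te}\qquad\text{for all }e\geq0,$$
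with functions $c_{s,t}$ that do not depend on $e$.

Summing over $0\leq s\leq k$ expresses $R(e,k)$ linearly in the $N=(k+1)(k^2+1)$ functions $c_{s,t}$. Consider the $N$ equations with $k^2\leq e<k^2+N$. When $e$ grows by one, the exponent of $q$ grows by $s(e+1)+t$, and in this range that quantity is strictly increasing in $(s,t)$ for the lexicographic order. So the diagonal term of the determinant is its unique term of highest degree, and the system is invertible over $\Q(q)$. Hence all the $c_{s,t}$ lie in $\mathcal{V}$, and so do the $R_s(e,k)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propsep}]
Let $r\geq0$. We count the structures in $R(e,k+r)$ together with an $r$-dimensional subspace $Z\subset U_0$. Once $Z\subset U$ and a complement are fixed, such a structure is the same as a structure counted by $R(e,k)$ on the quotient by $Z$, with a $Z$-valued cocycle. Therefore
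$$\sum_s\qb{s}{r}R_s(e,k+r)=\qb{k+r}{r}\sum_zq^{rz}R^z(e,k).$$
The left-hand side lies in $\mathcal{V}$ by Lemma~\ref{lemsocle}. The index $z$ runs from $0$ to $\binom{e+k+1}{2}$. Letting $r$ run over the same range gives a Vandermonde system, so $R^z(e,k)\in\mathcal{V}$. For fixed $e+k$ the system (\ref{eqdouble}) is triangular, and the claim follows.
\end{proof}

\subsection{The class of the Hilbert scheme}

\begin{thm}\label{thmmain}
There is an integer $d$ such that, for all $n\geq1$ with at most $d-1$ exceptions, each of the schemes $H=\Hilb_d(\A^n)$, $\Hilb_d(\mathbb{P}^n)$, $\Hilb_d(\A^n,0)$ has the following properties:
\begin{enumerate}
\item $E(H)$ is not a polynomial in $uv$;
\item the class of $H_\C$ in $K_0(\mathrm{Var}_\C)$ does not lie in $\Z[\mathbb{L}]$;
\item there is no finitely generated ring $R\subset\C$ such that $\#H(\F_q)$ is given by one polynomial in $q$ for all finite fields over $R$. In particular $\#H(\F_q)$ is not a quasi-polynomial, even after discarding finitely many characteristics.
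\end{enumerate}
\end{thm}

\begin{proof}
By Proposition~\ref{propsep} and Lemma~\ref{lemstratum}, the function $\#Q(\F_q)$ lies in $\mathcal{V}$. By Theorem~\ref{thmquadrics}, some $T(m,e)$ is therefore not Tate. Choose such a pair with $m$ minimal, and put $d=m+1$.

By (\ref{eqpunctual}), $\Hilb_{d'}(\A^n,0)$ is Tate for all $d'<d$ and all $n$. The polynomials $\pi_{m,0},\ldots,\pi_{m,m}$ form a basis of the polynomials of degree at most $m$ over $\Q(q)$. If $\Hilb_d(\A^n,0)$ were Tate for $d$ distinct values of $n$, interpolation in (\ref{eqpunctual}) would show that all the $T(m,e)$ are Tate. This proves (1) for the punctual scheme.

For a smooth variety $X$ of dimension $n$, Cheah's formula~\cite{Cheah,GLM} states that
$$\sum_{i\geq0}E(\Hilb_i(X))\,t^i=\mathrm{Exp}\Big(E(X)\cdot\mathrm{Log}\sum_{i\geq0}E(\Hilb_i(\A^n,0))\,t^i\Big).$$
Here $\mathrm{Exp}$ sends sums to products and $u^av^bt^i$ to $(1-u^av^bt^i)^{-1}$, and $\mathrm{Log}$ is its inverse. For $X=\A^n$ or $\mathbb{P}^n$, the minimality of $d$ gives
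$$E(\Hilb_d(X))\in E(X)\,E(\Hilb_d(\A^n,0))+\Z[L].$$
This proves (1) in the remaining cases, and (2) follows at once.

The first part of (3) follows from (1) and Theorem~\ref{thmkatz}. For the second, note that a quasi-polynomial of period $N$ is given by one polynomial on the finite fields over $\Z[1/N,e^{2\pi i/N}]$.
\end{proof}

\begin{rem}
The proof is effective. To obtain $T(167,40,820)$ one uses Lemma~\ref{lemsocle} only for $k\leq127+\binom{168}{2}=14155$, which gives $d<3\cdot10^{12}$. By~\cite{GMMR} one has $d\geq9$. We do not know the smallest value.
\end{rem}

\begin{thebibliography}{HJNTY25}

\bibitem[BBS13]{BBS} K.~Behrend, J.~Bryan and B.~Szendr\H{o}i, \emph{Motivic degree zero Donaldson--Thomas invariants}, Invent. Math. \textbf{192} (2013), 111--160.

\bibitem[BB03]{BB} P.~Belkale and P.~Brosnan, \emph{Matroids, motives, and a conjecture of Kontsevich}, Duke Math. J. \textbf{116} (2003), 147--188.

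\bibitem[BM92]{BM} M.~Brou\'e and G.~Malle, \emph{Th\'eor\`emes de Sylow g\'en\'eriques pour les groupes r\'eductifs sur les corps finis}, Math. Ann. \textbf{292} (1992), 241--262.

\bibitem[Che96]{Cheah} J.~Cheah, \emph{On the cohomology of Hilbert schemes of points}, J. Algebraic Geom. \textbf{5} (1996), 479--511.

\bibitem[CMPZ20]{CMPZ} B.~Csajb\'ok, G.~Marino, O.~Polverino and Y.~Zhou, \emph{MRD codes with maximum idealizers}, Discrete Math. \textbf{343} (2020).

\bibitem[ES87]{ES} G.~Ellingsrud and S.~A.~Str\o mme, \emph{On the homology of the Hilbert scheme of points in the plane}, Invent. Math. \textbf{87} (1987), 343--352.

\bibitem[FPS24]{FPS} G.~Farkas, R.~Pandharipande and A.~Sammartano, \emph{Irrational components of the Hilbert schemes of points}, arXiv:2405.11997.

\bibitem[GMMR24]{GMMR} M.~Graffeo, S.~Monavari, R.~Moschetti and A.~T.~Ricolfi, \emph{The motive of the Hilbert scheme of points in all dimensions}, arXiv:2406.14321.

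\bibitem[GLM06]{GLM} S.~M.~Gusein-Zade, I.~Luengo and A.~Melle-Hern\'andez, \emph{Power structure over the Grothendieck ring of varieties and generating series of Hilbert schemes of points}, Michigan Math. J. \textbf{54} (2006), 353--359.

\bibitem[HJNTY25]{HJNTY} M.~Hoyois, J.~Jelisiejew, D.~Nardin, B.~Totaro and M.~Yakerson, \emph{The Hilbert scheme of infinite affine space and algebraic K-theory}, J. Eur. Math. Soc. \textbf{27} (2025), 2037--2071.

\bibitem[Jel20]{Jel} J.~Jelisiejew, \emph{Pathologies on the Hilbert scheme of points}, Invent. Math. \textbf{220} (2020), 581--610.

\bibitem[Kat08]{Katz} N.~M.~Katz, \emph{E-polynomials, zeta-equivalence, and polynomial-count varieties}, appendix to T.~Hausel and F.~Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. \textbf{174} (2008), 555--624.

\bibitem[Poo08]{Poo} B.~Poonen, \emph{The moduli space of commutative algebras of finite rank}, J. Eur. Math. Soc. \textbf{10} (2008), 817--836.

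\bibitem[SS10]{SS} M.~Sch\"utt and T.~Shioda, \emph{Elliptic surfaces}, Adv. Stud. Pure Math. \textbf{60} (2010), 51--160.

\bibitem[Sin23]{Sink} E.~Sink, \emph{Line configurations and K3 surfaces}, preprint, 2023.

\end{thebibliography}

\end{document}
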